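\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\rk}{\mathrm{rk}}
\newcommand{\cl}{\mathrm{cl}}
\renewcommand{\theenumi}{\alph{enumi}}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{SettingNotation}[Theorem]{Setting and Notation}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title[Level sets and colorings of matroids]{Level sets of monomials and efficient colorings of intersections of matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A classical algorithm of Edmonds partitions a matroid into the fewest possible independent sets. For an intersection of $k$ matroids, each of chromatic number at most $p$, general bounds linear in $k$ have required non-constructive topological arguments, while the best general polynomial time algorithm uses $(k^2-k)p$ colors. We close this gap with a deterministic polynomial time algorithm that uses at most $k(p-1)+1$ colors. This is the bound that greedy coloring gives for partition matroids, and for every $p$ it is attained for infinitely many $k$. It proves the conjectured bound $(k-1)p+1$ of Aharoni, Berger, Guo, and Kotlar whenever $k\ge p$. The algorithm also works for list colorings and for matroids on overlapping ground sets, and the same bound holds for on-line list coloring. Our approach resembles the level set argument that describes symbolic powers of Stanley-Reisner ideals of matroids. We encode a coloring of each matroid as a monomial and show, by an exchange, that the level sets of an extremal product of such monomials are independent in every matroid.
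\end{abstract}

\maketitle

\section{Introduction}

The chromatic number of a simplicial complex is the least number of faces needed to cover its vertices. For a matroid, Edmonds~\cite{Ed} gave both a formula and an efficient algorithm. Intersections of matroids, which model edge colorings of hypergraphs and Rota's basis conjecture, are much harder. Already for two matroids, the chromatic number cannot be found with polynomially many independence tests~\cite{BS}. One therefore compares the chromatic number of the intersection $\Delta$ of matroids $M_1,\ldots,M_k$ with its obvious lower bound $p=\max_i\chi(M_i)$.

If all the $M_i$ are partition matroids, then each element conflicts with at most $\sum_i(\chi(M_i)-1)$ others, and greedy coloring gives
\begin{equation}\label{eq:main}
\chi(\Delta)\le 1+\sum_{i=1}^k\bigl(\chi(M_i)-1\bigr)\le k(p-1)+1 .
\end{equation}
This argument fails for general matroids, where an element may be spanned by many color classes. Using topology, Aharoni and Berger~\cite{AB} proved $\chi(\Delta)\le 2p$ for $k=2$, and Berger and Guo~\cite{BG} refined this to $\chi(M_1)+\chi(M_2)$, also for list colorings. Aharoni, Berger, and Ziv~\cite{ABZ} proved \eqref{eq:main} for two matroids with chromatic numbers $(2,2)$ or $(2,3)$. For arbitrary $k$, Aharoni, Berger, Guo, and Kotlar~\cite[Section~7]{ABGK} proved the bound $(2k-1)p$, again by topology. They conjectured the bound $kp$ and, more strongly, the bound $(k-1)p+1$.

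The topological proofs do not give efficient algorithms, and finding good colorings has become a problem in its own right. The first approach was to replace each matroid by a partition matroid~\cite{BSY,IMP}, which cannot be done in general with only a constant factor loss~\cite{AKKO,LMP}. Arndt, Moseley, Pruhs, and Zlatin~\cite{AMPZ} attained \eqref{eq:main} in polynomial time when all but one of the $M_i$ are partition matroids. For arbitrary matroids, Arndt, Moseley, Pruhs, Swamy, and Zlatin~\cite{AMPSZ} gave an algorithm using $(k^2-k)p$ colors. They also reached $(1+\varepsilon)p$ colors when $k=2$ and $p$ is large compared with the logarithm of the number of elements. Under a similar largeness assumption, Adamczyk, Arndt, Moseley, Pruhs, and Zlatin~\cite{AAMPZ} obtained $O(k\log k)\,p$ colors. These works leave open whether $O(kp)$ colors can be achieved in polynomial time.

In this paper we settle that problem. We prove that \eqref{eq:main} holds for all matroids, and that such a coloring can be found deterministically in time polynomial in $k$ and the number of elements (Theorem~\ref{thm:algorithm}). The result is a $k$-approximation algorithm, and no ratio $k^{1-\varepsilon}$ is possible unless $\mathrm{P}=\mathrm{NP}$ (Remark~\ref{rem:hard}). For every $p$, the bound $k(p-1)+1$ is attained for infinitely many $k$ (Theorem~\ref{thm:sharp}). It implies the weaker conjecture of~\cite{ABGK} in general and the stronger one whenever $k\ge p$ (Corollary~\ref{cor:main}). We do not prove the stronger conjecture for $p>k$.

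Our proof resembles an argument from commutative algebra. DiPasquale, Fouli, Kumar, and Toh\v{a}neanu~\cite[Theorem~5.8 and Proposition~A.3]{DFKT}, and independently Mantero and Nguyen~\cite{MN}, described the symbolic powers of the Stanley-Reisner ideal of a matroid. The proof in~\cite{DFKT} takes a minimal monomial generator and peels off the level sets of its exponent vector from the top. Basis exchange then shows that minimality forces each layer to be the complement of a flat of the dual matroid. We consider level sets for a different family of monomials. A coloring of $M_i$ by the integers $0,\ldots,\chi(M_i)-1$ is an exponent vector, and we multiply one such monomial for each $i$. The exponents of the product take at most $1+\sum_i(\chi(M_i)-1)$ values. An exchange shows that, if the product is extremal, then each of its level sets is independent in every $M_i$.

The paper is organized in the following way. Section~\ref{sec:prelim} collects background. In Section~\ref{sec:level} we prove the exchange property and deduce \eqref{eq:main}. Section~\ref{sec:algorithm} turns the proof into an algorithm, which also handles lists. In Section~\ref{sec:online} we choose the level sets one at a time and obtain the same bound for on-line list coloring. Section~\ref{sec:sharp} treats sharpness, and Section~\ref{sec:ideals} translates the bound back to Stanley-Reisner ideals. We end with some questions in Section~\ref{sec:questions}.

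\textbf{Attribution:} We borrow two ideas. Exchanging along a shortest path or cycle is the standard device of matroid partition and intersection~\cite{Ed,Sch}. The choice of an extremal exponent vector was suggested by the tropical Combinatorial Nullstellensatz of Grigoriev and Podolskii~\cite{GP}; see Remark~\ref{rem:det}.

\section{Preliminaries on matroids and colorings}\label{sec:prelim}

\subsection{Matroids}
We follow~\cite{Ox}, and we write $\rk$ and $\cl$ for rank and closure. We abbreviate $B\cup\{f\}$ and $B\setminus\{e\}$ to $B+f$ and $B-e$. Two standard facts will be needed. If $C$ is a circuit and $e\in C$, then $e\in\cl(C-e)$. If $B$ is independent and $B+f$ is dependent, then $B+f$ contains exactly one circuit, and this circuit contains $f$.

For a loopless matroid $M$, let $\chi(M)$ be the least number of independent sets covering the ground set. In algorithmic statements, a matroid is given by an oracle that tests independence.

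\begin{Theorem}[Edmonds~\cite{Ed}]\label{thm:edmonds}
If $M$ is a loopless matroid on a nonempty ground set, then $\chi(M)=\max_{A\neq\emptyset}\lceil |A|/\rk(A)\rceil$. A partition into $\chi(M)$ independent sets can be found in deterministic polynomial time.
\end{Theorem}

\subsection{Colorings of intersections}
It costs nothing to let the matroids have different ground sets, so we work in the following generality.

\begin{SettingNotation}\label{set:main}
Let $E$ be a set of size $n$. For $i\in[k]$, let $M_i$ be a loopless matroid on a nonempty subset $E_i\subseteq E$, and put $p_i=\chi(M_i)$.
\begin{enumerate}
\item Let $\Delta$ be the complex of all $A\subseteq E$ such that $A\cap E_i$ is independent in $M_i$ for every $i$. Thus $A\in\Delta$ if and only if $A$ contains no circuit of any $M_i$.
\item For $e\in E$, put $a_e=\sum_{i\,:\,e\in E_i}(p_i-1)$.
\end{enumerate}
\end{SettingNotation}

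A \emph{coloring} of $\Delta$ is a function on $E$ all of whose fibers are faces of $\Delta$. Given lists $L(e)$ for $e\in E$, an \emph{$L$-coloring} is a coloring $c$ with $c(e)\in L(e)$ for all $e$. The \emph{list chromatic number} $\chi_\ell(\Delta)$ is the least $q$ such that an $L$-coloring exists whenever all lists have size $q$. Clearly $\chi(\Delta)\le\chi_\ell(\Delta)$.

\section{Level sets of products of monomials}\label{sec:level}

In this section we prove the exchange property on which all our results rest (Proposition~\ref{prop:rotate}). It says that the colors of a single matroid can always be rearranged inside any prescribed circuit.

\begin{Definition}
Let $M$ be a loopless matroid on a ground set $F$. A \emph{labeling} of $M$ is a function $m:F\to\{0,\ldots,\chi(M)-1\}$ whose level sets $m^{-1}(j)$ are all independent.

In Setting and Notation~\ref{set:main}, we extend labelings of $M_i$ by zero to $E$. We let $\Sigma$ be the set of all sums $\sigma=m_1+\cdots+m_k$, where $m_i$ is a labeling of $M_i$.
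\end{Definition}

In other words, $\Sigma$ consists of the exponent vectors of the products $x^{m_1}\cdots x^{m_k}$. It is finite and nonempty, and $0\le\sigma(e)\le a_e$ for all $\sigma\in\Sigma$ and $e\in E$.

\begin{Proposition}\label{prop:rotate}
Let $m$ be a labeling of a matroid $M$, and let $C$ be a circuit of $M$. Then there is a labeling $m'\neq m$ such that
\begin{enumerate}
\item $m'$ agrees with $m$ outside $C$, and
\item the values of $m'$ on $C$ are a rearrangement of the values of $m$ on $C$.
\end{enumerate}
Such a labeling can be found in polynomial time with at most $|C|^2$ independence tests.
\end{Proposition}

\begin{proof}
Put $B_j=m^{-1}(j)$. Form a directed graph on $C$ with an arc $e\to f$ whenever $m(f)\neq m(e)$ and $B_{m(e)}-e+f$ is independent.

We first check that every $e\in C$ has an outgoing arc. Let $j=m(e)$. We have $e\in\cl(C-e)$ and $e\notin\cl(B_j-e)$, so some $f\in C-e$ lies outside $\cl(B_j-e)$. Then $f\notin B_j$ and $B_j-e+f$ is independent. Hence $e\to f$ is an arc.

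The graph therefore has a directed cycle. Let $Z$ be the vertex set of a shortest one, and write $e^+$ for the successor of $e\in Z$ on this cycle. The only arc from $e\in Z$ to a vertex of $Z$ is $e\to e^+$, since any other would close a shorter cycle. Define
\[
m'(e^+)=m(e)\quad\text{for } e\in Z,\qquad m'(g)=m(g)\quad\text{for } g\notin Z .
\]
Properties (a) and (b) are clear, and $m'\neq m$ because $m(e^+)\neq m(e)$.

It remains to show that $m'$ is a labeling. Fix $j$, and put $Z_j=Z\cap B_j$ and $R=B_j\setminus Z_j$. The $j$-th level set of $m'$ is
\[
B_j'=R\cup\{e^+ : e\in Z_j\},
\]
and $|B_j'|=|B_j|$. If $Z_j$ is empty, then $B_j'=B_j$. If $|Z_j|=1$, then $B_j'$ is independent by the definition of an arc.

Now suppose $|Z_j|\ge2$. Let $e\in Z_j$ and $f=e^+$, so that $f\notin B_j$. For each $g\in Z_j-e$ there is no arc $g\to f$, so $B_j-g+f$ is dependent. Consequently $B_j+f$ contains a unique circuit $D$, and $D$ avoids $Z_j-e$. Moreover $e\in D$, since $B_j-e+f$ is independent. It follows that $D-e\subseteq R+f$, and hence $e\in\cl(B_j')$. This holds for every $e\in Z_j$, so $B_j\subseteq\cl(B_j')$. Therefore $\rk(B_j')\ge|B_j|=|B_j'|$, and $B_j'$ is independent.

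Finally, the graph is built with at most $|C|^2$ independence tests, and a shortest cycle is found by breadth-first search.
\end{proof}

We will use the proposition in the following form.

\begin{Corollary}\label{cor:rotate}
Adopt Setting and Notation~\ref{set:main}. Let $\sigma\in\Sigma$, and let $C$ be a circuit of some $M_i$. Then there is $\sigma'\in\Sigma$ such that $\delta=\sigma'-\sigma$ is nonzero, is supported on $C$, and satisfies $\sum_{e\in C}\delta(e)=0$.
\end{Corollary}

\begin{proof}
Write $\sigma=m_1+\cdots+m_k$ and apply Proposition~\ref{prop:rotate} to $m_i$, leaving the other labelings unchanged.
\end{proof}

The next result is our analogue of the factorization in~\cite[Proposition~A.3]{DFKT}. When all $E_i$ equal $E$, it gives \eqref{eq:main}.

\begin{Theorem}\label{thm:level}
Adopt Setting and Notation~\ref{set:main}. If $\sigma\in\Sigma$ maximizes $\sum_{e\in E}\sigma(e)^2$, then every level set $\sigma^{-1}(j)$ is a face of $\Delta$. In particular, $\chi(\Delta)\le 1+\max_e a_e$.
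\end{Theorem}

\begin{proof}
Suppose that $\sigma^{-1}(j)$ contains a circuit $C$ of some $M_i$, and take $\sigma'=\sigma+\delta$ from Corollary~\ref{cor:rotate}. Then
\[
\sum_{e\in E}\sigma'(e)^2-\sum_{e\in E}\sigma(e)^2=2j\sum_{e\in C}\delta(e)+\sum_{e\in C}\delta(e)^2=\sum_{e\in C}\delta(e)^2>0,
\]
which contradicts the choice of $\sigma$.
\end{proof}

\begin{Example}[Graphs]
Let $G$ be a graph with vertex set $E$, and take one rank one matroid on the two ends of each edge. Then $\Delta$ is the independence complex of $G$, and $a_e$ is the degree of $e$. A choice of labelings is an orientation of $G$, and $\sigma$ is its in-degree function. Theorem~\ref{thm:level} recovers the known fact that $G$ has an orientation in which adjacent vertices have different in-degrees~\cite{BGP}.
\end{Example}

\begin{Remark}\label{rem:det}
The following picture motivated the proof, although we do not use it. Suppose that $M$ is represented by vectors $v_e$ and that its ground set is a disjoint union of $p$ bases. Consider the determinant with columns $(v_e,\,x_ev_e,\ldots,x_e^{p-1}v_e)$. By Laplace expansion, its monomials are exactly the $x^m$ with $m$ a labeling, and it vanishes when the variables on a circuit are equal. For such matroids over a common field, a product of these determinants is a nonzero polynomial of small degree in each variable, and any point where it does not vanish is a coloring. Proposition~\ref{prop:rotate} allows us to work with the exponent vectors alone, as in~\cite{GP}, so that no representation is needed.
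\end{Remark}

\section{A polynomial time coloring algorithm}\label{sec:algorithm}

The proof of Theorem~\ref{thm:level} uses only local maximality, and the quantity being maximized is a polynomially bounded integer. In this section we turn this into an algorithm. To allow lists, we replace the square by a convex function adapted to each list.

\begin{Theorem}\label{thm:algorithm}
Adopt Setting and Notation~\ref{set:main}, and let $L(e)$ be a list of at least $a_e+1$ colors for each $e\in E$. Then $\Delta$ has an $L$-coloring, and one can be found deterministically in time polynomial in $n$ and $k$.
\end{Theorem}

\begin{proof}
Keep exactly $a_e+1$ colors from each list, and rename the colors that remain as $0,\ldots,N-1$. Since $a_e\le k(n-1)$, we have $N\le kn^2$. Write
\[
L(e)=\{s_e(0)<s_e(1)<\cdots<s_e(a_e)\}.
\]
The algorithm is as follows.
\begin{itemize}
\item[(1)] Use Theorem~\ref{thm:edmonds} to find a labeling $m_i$ of each $M_i$.
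\item[(2)] Put $\sigma=m_1+\cdots+m_k$, and let $c(e)=s_e(\sigma(e))$. If $c$ is a coloring, return it.
\item[(3)] Otherwise, find an index $i$ and a circuit $C$ of $M_i$ on which $c$ is constant. Replace $m_i$ by the labeling given by Proposition~\ref{prop:rotate}, and return to step (2).
\end{itemize}
Step (2) takes at most $kn$ independence tests. In step (3), a circuit is found by deleting elements from a dependent set for as long as it stays dependent. Thus each iteration takes polynomial time, and any output is an $L$-coloring. It remains to bound the number of iterations.

For $0\le t\le a_e$ and $\sigma\in\Sigma$, define
\[
\varphi_e(t)=\sum_{h=1}^{t}\bigl(s_e(h-1)+s_e(h)\bigr),\qquad \Phi(\sigma)=\sum_{e\in E}\varphi_e(\sigma(e)).
\]
The $h$-th summand of $\varphi_e$ is at least $2s_e(t)+1$ when $h>t$, and at most $2s_e(t)-1$ when $h\le t$. Therefore, for all $0\le t,t'\le a_e$,
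\begin{equation}\label{eq:convex}
\varphi_e(t')-\varphi_e(t)\ge 2s_e(t)\,(t'-t)+|t'-t| .
\end{equation}
Suppose that step (3) changes $\sigma$ to $\sigma+\delta$, and let $\gamma$ be the value of $c$ on $C$. The integer vector $\delta$ is nonzero, is supported on $C$, and has sum zero. By \eqref{eq:convex},
\[
\Phi(\sigma+\delta)-\Phi(\sigma)\ge 2\gamma\sum_{e\in C}\delta(e)+\sum_{e\in C}|\delta(e)|\ge 2 .
\]
On the other hand, $0\le\Phi\le 2N\sum_e a_e$ on $\Sigma$. Hence step (3) is performed at most $N\sum_e a_e\le k^2n^4$ times.
\end{proof}

For $k=1$ this is Seymour's theorem that $\chi_\ell(M)=\chi(M)$~\cite{Se}. We record the consequences for matroids on a common ground set.

\begin{Corollary}\label{cor:main}
Let $M_1,\ldots,M_k$ be loopless matroids on $E$, let $\Delta$ be their intersection, and put $p=\max_i\chi(M_i)$. Then we have the following.
\begin{enumerate}
\item $\chi_\ell(\Delta)\le 1+\sum_{i=1}^k(\chi(M_i)-1)\le k(p-1)+1$.
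\item A coloring of $\Delta$ with at most $k(p-1)+1\le k\chi(\Delta)$ colors can be found in deterministic polynomial time.
\item If $k\ge p$, then $\chi(\Delta)\le\chi_\ell(\Delta)\le(k-1)p+1$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Parts (a) and (b) follow from Theorem~\ref{thm:algorithm} and the inequality $p\le\chi(\Delta)$. For part (c), note that $k(p-1)+1=(k-1)p+1-(k-p)$.
\end{proof}

Theorem~\ref{thm:algorithm} gives the same bound $k(p-1)+1$ for any number of matroids, provided that each element lies in at most $k$ of their ground sets.

\section{On-line list colorings}\label{sec:online}

In this section we show that the lists need not be known in advance. Here the argument resembles~\cite{DFKT} more closely, fixing the top layer of the exponent vector first and then moving down.

The on-line list coloring game of Schauz~\cite{Sc} and Zhu~\cite{Zh} is played as follows. In round $t$, Lister presents a nonempty set $X_t$ of uncolored elements, and Painter colors a subset $I_t\subseteq X_t$, which must be a face of $\Delta$. Given a function $\ell:E\to\mathbb{Z}_{>0}$, Lister wins if some $e$ is still uncolored after being presented $\ell(e)$ times. Painter wins if all elements get colored. For a single matroid, the next theorem is due to Laso\'n and Lubawski~\cite{LL}.

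\begin{Theorem}\label{thm:online}
Adopt Setting and Notation~\ref{set:main}. Painter has a winning strategy for $\ell(e)=a_e+1$.
\end{Theorem}

\begin{proof}
Let $n_t(e)$ be the number of times that $e$ is presented in rounds $1,\ldots,t$. For $\sigma\in\Sigma$, put
\[
U_t(\sigma)=\{e\in X_t : \sigma(e)>a_e-n_t(e)\}.
\]
Set $\Sigma_0=\Sigma$. In round $t$, Painter chooses $I_t$ to be maximal under inclusion among the sets $U_t(\sigma)$ with $\sigma\in\Sigma_{t-1}$, and puts $\Sigma_t=\{\sigma\in\Sigma_{t-1}:U_t(\sigma)=I_t\}$. Each $\Sigma_t$ is nonempty. We claim that
\begin{equation}\label{eq:invariant}
\sigma(e)\le a_e-n_t(e)\quad\text{whenever $\sigma\in\Sigma_t$ and $e$ is uncolored after round $t$.}
\end{equation}
This is clear if $n_t(e)=0$. Otherwise, let $u\le t$ be the last round in which $e$ was presented. Then $e\notin I_u=U_u(\sigma)$ and $n_u(e)=n_t(e)$, which gives the claim. Since $\sigma(e)\ge0$, an uncolored element has been presented at most $a_e$ times. So the game ends with every element colored, and we need only check that each $I_t$ is a face.

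Suppose that $I_t$ contains a circuit $C$ of some $M_i$. Pick $\sigma\in\Sigma_t$, and let $\sigma'$ be given by Corollary~\ref{cor:rotate}. Then $\sigma'=\sigma$ outside $C$, and $\sigma'(f)>\sigma(f)$ for some $f\in C$.

We show by induction that $\sigma'\in\Sigma_u$ for $0\le u<t$. The case $u=0$ is clear, so let $1\le u<t$ and assume $\sigma'\in\Sigma_{u-1}$. The elements of $C$ are not colored before round $t$, so $I_u=U_u(\sigma)$ is disjoint from $C$. Hence $I_u\subseteq U_u(\sigma')$. Equality holds by the maximality of $I_u$, and so $\sigma'\in\Sigma_u$.

In particular $\sigma'\in\Sigma_{t-1}$. Using \eqref{eq:invariant} and the fact that $f\in U_t(\sigma)$, we obtain
\[
\sigma'(f)\le a_f-n_{t-1}(f)=a_f-n_t(f)+1\le\sigma(f),
\]
a contradiction.
\end{proof}

\section{Matroids for which the bound is attained}\label{sec:sharp}

Let $g(k,p)$ be the largest chromatic number of an intersection of $k$ matroids on a common ground set, each with chromatic number at most $p$. In this section we combine Corollary~\ref{cor:main} with two classical constructions to determine $g(k,p)$ in many cases.

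\begin{Example}[Resolvable designs]\label{ex:design}
Suppose that $E$ has $k$ partitions into blocks of size $p$ such that every pair of elements lies in exactly one block. Then $|E|=k(p-1)+1$. Let $M_i$ be the matroid whose independent sets meet each block of the $i$-th partition at most once. Then $\chi(M_i)=p$, and no two elements form a face of the intersection. Hence $\chi(\Delta)=k(p-1)+1$.
\end{Example}

\begin{Example}[The complete graph $K_4$]\label{ex:K4}
Let $E$ be the edge set of $K_4$ and let $M_1$ be its graphic matroid. Let $M_2$ be the partition matroid whose blocks are the three perfect matchings. Both have chromatic number $2$. In a $2$-coloring of the intersection, each class would contain one edge from each perfect matching, so it would be a triangle or a star. The complement of a star is a triangle, so one class would be dependent in $M_1$. Hence $\chi(\Delta)\ge3$.
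\end{Example}

\begin{Theorem}\label{thm:sharp}
Let $p\ge2$. Then $g(k,p)=k(p-1)+1$ in each of the following cases:
\begin{enumerate}
\item $p$ is a prime power and $k=1+p+\cdots+p^{d-1}$ for some $d\ge1$;
\item $p=2$, and $k$ is odd or $k=2$;
\item $k\equiv1\pmod p$ and $k$ is sufficiently large in terms of $p$.
\end{enumerate}
Moreover, for fixed $p$ and all sufficiently large $k$, we have $0\le k(p-1)+1-g(k,p)\le(p-1)^2$.
\end{Theorem}

\begin{proof}
The upper bound is Corollary~\ref{cor:main}. For (a), apply Example~\ref{ex:design} to the parallel classes of lines in $\mathbb{F}_p^d$. For (b), use a decomposition of $K_{k+1}$ into perfect matchings when $k$ is odd, and Example~\ref{ex:K4} when $k=2$.

Ray-Chaudhuri and Wilson~\cite{RW} proved that partitions as in Example~\ref{ex:design} exist whenever $|E|\equiv p\pmod{p(p-1)}$ and $|E|$ is sufficiently large. For $|E|=k(p-1)+1$, this congruence is equivalent to $k\equiv1\pmod p$, which gives (c). The last statement follows from (c), because repeating a matroid shows that $g(k,p)$ is nondecreasing in $k$.
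\end{proof}

\begin{Remark}\label{rem:hard}
A standard reduction shows that the ratio in Corollary~\ref{cor:main}(b) is close to optimal. Given a graph on $\mathbb{Z}/n$, group its edges $\{u,v\}$ according to the value of $u+v$. This gives $n$ matchings, so the independence complex of the graph is an intersection of $k=n$ partition matroids. For every $\varepsilon>0$, it is NP-hard to approximate the chromatic number of an $n$-vertex graph within $n^{1-\varepsilon}$~\cite{Zu}. Thus no polynomial time algorithm has ratio $k^{1-\varepsilon}$ for all $k$, unless $\mathrm{P}=\mathrm{NP}$.
\end{Remark}

\section{Sums of Stanley-Reisner ideals of matroids}\label{sec:ideals}

We now return to ideals. Let $I_1,\ldots,I_k$ be the Stanley-Reisner ideals of matroids $M_1,\ldots,M_k$ on $E$. The Stanley-Reisner ideal of their intersection is $I_1+\cdots+I_k$.

For the Stanley-Reisner ideal $I$ of a complex, let $I^{\{q\}}$ be generated by the squarefree monomials $x^A$ such that $A$ is not a union of $q$ faces. This is the ideal of the $q$-th secant variety of the corresponding union of coordinate subspaces; see~\cite{SS}. Our bound says that these ideals satisfy the familiar containment for ordinary powers of a sum.

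\begin{Corollary}
For all positive integers $q_1,\ldots,q_k$, and $q=1+\sum_i(q_i-1)$, we have
\[
(I_1+\cdots+I_k)^{\{q\}}\subseteq I_1^{\{q_1\}}+\cdots+I_k^{\{q_k\}} .
\]
\end{Corollary}

\begin{proof}
Both sides are squarefree monomial ideals. Suppose that $A\neq\emptyset$ and that $x^A$ does not lie in the right side. Then each restriction $M_i|A$ is loopless and has chromatic number at most $q_i$. By Corollary~\ref{cor:main}(a), $A$ is a union of $q$ common independent sets. Hence $x^A$ does not lie in the left side.
\end{proof}

\begin{Remark}
The number of colors in \eqref{eq:main} can be read from the invariants studied in~\cite{DFKT}. Let $M$ be a loopless matroid with at least one circuit, and let $I$ be its Stanley-Reisner ideal. The generalized Hamming weight $d_r(M)$ is the least size of a set $A$ with $|A|-\rk(A)=r$. By~\cite[Theorem~3.4]{DFKT}, the Waldschmidt constant of $I$ is $\widehat{\alpha}(I)=\min_r d_r(M)/r$. Theorem~\ref{thm:edmonds} then gives
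\[
\chi(M)-1=\max_r\left\lceil\frac{r}{d_r(M)-r}\right\rceil=\left\lceil\frac{1}{\widehat{\alpha}(I)-1}\right\rceil .
\]
\end{Remark}

\section{Concluding remarks and questions}\label{sec:questions}

When $p>k$, our bound exceeds the conjectured value $(k-1)p+1$ by $p-k$. The first remaining case is $p=k+1$, which for $k=2$ is the case $p=3$ of the conjecture of Aharoni and Berger~\cite{AB}. Since \eqref{eq:main} extends the greedy bound for graphs, one may hope to save a color as in Brooks' theorem.

\begin{Question}
For which matroids does equality hold in the first inequality of \eqref{eq:main}? Is $g(k,k+1)\le k^2$ for all $k\ge2$?
\end{Question}

For $p=2$ and even $k$, Theorem~\ref{thm:sharp} and the monotonicity of $g$ show that $g(k,2)$ is either $k$ or $k+1$.

\begin{Question}
Is $g(k,2)=k+1$ for some even $k\ge4$?
\end{Question}

Finally, the strategy in Theorem~\ref{thm:online} searches over all of $\Sigma$, unlike the algorithm in Theorem~\ref{thm:algorithm}.

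\begin{Question}
Does Painter have a polynomial time winning strategy for $\ell(e)=a_e+1$?
\end{Question}

\end{document}
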